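\documentclass[12pt,reqno,a4paper]{amsart}
\usepackage{fullpage}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumerate}
\usepackage[T1]{fontenc}
\usepackage[hidelinks]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{ques}[thm]{Question}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{conj}[thm]{Conjecture}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\calA}{\mathcal{A}}
\newcommand{\calF}{\mathcal{F}}
\newcommand{\calG}{\mathcal{G}}
\newcommand{\calM}{\mathcal{M}}
\newcommand{\calN}{\mathcal{N}}
\newcommand{\calO}{\mathcal{O}}
\newcommand{\calQ}{\mathcal{Q}}
\newcommand{\calR}{\mathcal{R}}
\newcommand{\calU}{\mathcal{U}}
\newcommand{\calY}{\mathcal{Y}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\Gr}{\mathrm{Gr}}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Hom}{Hom}
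\DeclareMathOperator{\codim}{codim}
\DeclareMathOperator{\Sing}{Sing}

\title{Dimensions of Fano schemes of linear spaces on hypersurfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
Let $X\subset\PP^n_\CC$ be a smooth hypersurface of degree $d\ge3$, and put
$D=\binom{d+k-1}{k}$. For $d\ge4$ and $k\ge30d$, we prove that the Fano scheme
of $k$-planes on $X$ has the expected dimension whenever $n\ge D$. This range
is optimal. For all $d$ and $k$, we prove the same conclusion in a range that is
asymptotically optimal as $k/d$ tends to zero or to infinity. We also prove the
sharp Beheshti--Starr bound for $k$-planes for every $k$. For $k=1$ these
results recover Yu's theorem on the de Jong--Debarre conjecture.
\end{abstract}
\maketitle

\section{Introduction}\label{sec:intro}
We work over $\CC$, apart from a reduction to finite fields in
\S\ref{sec:sums}, and varieties are irreducible. Let $X\subset\PP^n$ be a smooth
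hypersurface of degree $d\ge3$, and let $k\ge1$. The Fano scheme $F_k(X)$ of
$k$-planes on $X$ is the zero scheme of a section of a vector bundle of rank
$\binom{d+k}{k}$ on $\Gr(k+1,n+1)$. Each of its components therefore has
dimension at least the expected dimension
\[
 \delta=\delta(n,d,k)=(k+1)(n-k)-\binom{d+k}{k}.
\]

\begin{ques}[Beheshti--Riedl {\cite[\S1]{BR}}]\label{ques:BR}
For which $(n,d,k)$ does $\dim F_k(X)=\delta$ hold for every smooth $X$?
\end{ques}

In large degree, the largest families are expected to come from linear spaces
of maximal dimension. The following is the question of Beheshti and Starr
\cite[Question~1.3]{B05}. See also \cite[\S1]{BR}.

\begin{conj}[Beheshti--Starr]\label{conj:BS}
Put $h=\lfloor(n-1)/2\rfloor$. If $d\ge n-2k+2$, then every component of
$F_k(X)$ has dimension at most $(k+1)(h-k)+(n-2h-1)$.
\end{conj}
The last term is zero for odd $n$. For even $n$ it equals one, and allows for
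a one-parameter family of $h$-planes.

Yu \cite[Theorem~1.3]{Yu} settles both problems for lines, where the range in
Question~\ref{ques:BR} is $n\ge d$, as de Jong and Debarre conjectured. Put
\[
 D=\binom{d+k-1}{k}.
\]
For $k\ge2$, the best range known to us is due to Beheshti--Riedl. They prove
the expected dimension for $n\ge2D+k-2$ and irreducibility for $n\ge2D+k$
\cite[\S3]{BR}. They also remark that they know of no conjecture for the optimal
range. Beheshti proves Conjecture~\ref{conj:BS} for $k\ge(n-1)/4$ \cite{B05}.
Our main result is the following.

\begin{thm}\label{thm:main}
Let $X\subset\PP^n_\CC$ be a smooth hypersurface of degree $d\ge3$, and let
$k\ge1$.
\begin{enumerate}[(i)]
\item If $d\ge4$, $k\ge30d$ and $n\ge D$, then $F_k(X)$ is nonempty of pure
dimension $\delta$. If moreover $n\ge D+1$, it is irreducible.
\item For arbitrary $d$ and $k$, the scheme $F_k(X)$ is nonempty of pure
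dimension $\delta$ if
\[
 n+1\ge\min\left\{D+\binom{d+k-2}{k-1},\ \binom{d+k+1}{k+2}\right\}.
\]
\item If $d\ge n-2k+2$, then every component of $F_k(X)$ has dimension at most
$(k+1)(h-k)+(n-2h-1)$, where $h=\lfloor(n-1)/2\rfloor$.
\end{enumerate}
\end{thm}

The Fermat hypersurface shows that both bounds on $n$ in (i), and the dimension
bound in (iii), are sharp. See \S\ref{subsec:fermat}. Thus (i) answers
Question~\ref{ques:BR} for $d\ge4$ and $k\ge30d$, and (iii) proves
Conjecture~\ref{conj:BS}. For $k=1$, parts (ii) and (iii) are the two parts of
Yu's theorem. The two terms in (ii) equal
\[
 \Bigl(1+\frac{k}{d+k-1}\Bigr)D
 \qquad\text{and}\qquad
 \Bigl(1+\frac{d-1}{k+1}\Bigr)\Bigl(1+\frac{d-1}{k+2}\Bigr)D.
\]
Their minimum is always less than $1.76D$, and it is $(1+o(1))D$ as $k/d$ tends
to zero or to infinity. We expect that $n\ge D$ always suffices. We do not prove
this for $2\le k<30d$, or for cubics with $k\ge2$.

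Part (i) rests on a dimension estimate for families of forms, in which $X$ does
not appear.

\begin{thm}\label{thm:forms}
Let $\calY$ be a closed $\GL_{k+1}$-stable subvariety of the space of forms of
degree $d\ge3$ in $t_1,\ldots,t_{k+1}$. Let $\gamma\ge0$ be the largest integer
such that $t_1^d+\cdots+t_\gamma^d\in\calY$. Then
\[
 \dim\calY\le\frac{\gamma}{2}\binom{d+k+1}{k+2}.
\]
If $d\ge4$ and $k\ge30d$, then either $\dim\calY\le\gamma D/2$, or every member
of $\calY$ has a linear factor.
\end{thm}

Our estimate for lines allows singular equations. As a by-product we obtain the
conjecture of Landsberg--Tommasi \cite[Conjecture~1.1]{LT}, which is left open
in \cite[\S6.4]{Yu}.

\begin{cor}\label{cor:LT}
Let $X'\subset\PP^n_\CC$ be any hypersurface of degree $d\ge n$, and let
$S\subset F_1(X')$ be a closed subvariety of dimension at least $n-2$. If a point
$x$ lies on a line of $S$, then some line of $S$ through $x$ meets $\Sing X'$.
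\end{cor}

We use two arguments. The first applies Yu's cone construction to the variety
of planes containing a fixed smaller plane, whose singularities are bounded by
a lemma of Beheshti--Riedl. It is strongest when $k$ is small compared with $d$.
The second counts points over finite fields by means of Deligne's estimate. The
exponential sums are indexed by forms in $k+1$ variables, and
Theorem~\ref{thm:forms} shows that large sums are rare. The forms with a linear
factor give a second main term, which cancels against the linearly dependent
tuples of vectors.

The first argument occupies \S\ref{sec:cone} and \S\ref{sec:flags}. We prove
Theorem~\ref{thm:forms} in \S\ref{sec:forms} and estimate the exponential sums
in \S\ref{sec:sums}. Section~\ref{sec:proof} contains the proofs of
Theorem~\ref{thm:main} and Corollary~\ref{cor:LT}, followed by the examples.
Section~\ref{sec:comparison} discusses earlier methods and the remaining cases.

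\section{The Conormal Determinant on a Cone of Lines}\label{sec:cone}
We extend Yu's inequality \cite[Theorem~1.4]{Yu} to several equations whose
differentials may become dependent. Throughout the paper, $N=n+1$, $V=\CC^N$
and $\PP^n=\PP(V)$. We start with a variant of the de Rham--Saito division lemma.

\begin{lem}\label{lem:koszul}
Let $L$ be a nef and big line bundle on a smooth projective variety $W$. Let
$\theta_i\in V^*\otimes H^0(L^{a_i})$, with $a_i\ge0$ and $1\le i\le c$, be
linearly independent at every point of $W$. Suppose that
$\omega\in\bigwedge^rV^*\otimes H^0(L^b)$ is nonzero and that
$\omega\wedge\theta_i=0$ for all $i$. If $0\le r-c<\dim W$, then
$b\ge a_1+\cdots+a_c$.
\end{lem}
\begin{proof}
The $\theta_i$ make $\calG=\bigoplus_iL^{-a_i}$ a subbundle of
$V^*\otimes\calO_W$. Let $\calQ$ be the quotient, and put $s=r-c$ and
$e=b-\sum a_i$. The $r$-forms killed by every $\theta_i$ form the subbundle
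$\det\calG\otimes\bigwedge^s\calQ$. Hence $\omega$ is a nonzero section of
$\bigwedge^s\calQ\otimes L^e$. Consider the Koszul resolution
\[
 0\to\Sym^s\calG\to\Sym^{s-1}\calG\otimes V^*\to\cdots\to
 {\textstyle\bigwedge^s}V^*\otimes\calO_W\to{\textstyle\bigwedge^s}\calQ\to0.
\]
If $e<0$, then after twisting by $L^e$ each of the $s+1$ resolving terms is a sum
of negative powers of $L$. By Kawamata--Viehweg vanishing
\cite[Theorem~4.3.1]{Laz}, these have no cohomology in degrees less than
$\dim W$. Since $s<\dim W$, we get $H^0(\bigwedge^s\calQ\otimes L^e)=0$, a
contradiction.
\end{proof}

Let $S\subset\Gr(2,V)$ be a closed subvariety of dimension $m$. Let $Y$ be the
union of its lines, and put $y=\dim Y$. For $x\in Y$, let $C_x$ be the union of
the lines of $S$ through $x$. We set $\dim\emptyset=-1$.

\begin{prop}\label{prop:lines}
Let $f_1,\ldots,f_c$ be forms of degrees $d_i\ge1$ vanishing on $Y$, with
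$1\le c\le n-y$. Let $\Sigma\subset Y$ be the locus where $df_1,\ldots,df_c$ are
linearly dependent. Suppose that $\dim(\Sigma\cap C_x)\le\sigma$ for general
$x\in Y$, and that $m\ge n-c+\sigma$. Then
\[
 m\le2y-2-\sum_{i=1}^c(d_i-1).
\]
\end{prop}
\begin{proof}
Put $r=n-y$. The conormal spaces at the smooth points of $Y$ define a rational
map $\Gamma\colon Y\dashrightarrow\PP(\bigwedge^rV^*)$. For a line $\ell$ of $S$
meeting the smooth locus, $\Gamma|_\ell$ extends to a morphism. Let $b_\ell$ be
the degree of the pullback of $\calO(1)$. By \cite[Proposition~2.1]{Yu},
\begin{equation}\label{eq:upper}
 m\le2y-2-b_\ell
\end{equation}
for $\ell$ in a dense open subset $S^\circ\subset S$. We recall the argument,
which does not involve a hypersurface. The affine tangent spaces of $Y$ along
$\ell=\PP(A)$ extend to a subbundle $\calA\subset V\otimes\calO_\ell$ of rank
$y+1$ and degree $-b_\ell$, containing $A\otimes\calO_\ell$. Then
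$\calM=(\calA/A)(1)$ is a subbundle of $N_{\ell/\PP^n}$ of rank $y-1$ and degree
$y-1-b_\ell$. For general $\ell$, generic smoothness of evaluation shows that
$T_\ell S\subset H^0(\calM)$ and that these sections generate $\calM$
generically. So $\calM$ has no negative summand, and
$m\le h^0(\calM)=2y-2-b_\ell$.

Choose a general point $x\in Y$. It is a smooth point, and the lines of $S$
through $x$ have a component $T$ of dimension $m+1-y$ which meets $S^\circ$.
Let $\calU\to T'$ be the universal line over a resolution $T'$ of $T$. Let
$e\colon\calU\to C_x$ be the evaluation map, let $\calU_0$ be the section
contracted to $x$, and put $L=e^*\calO(1)$. The map $e$ is birational onto its
image.

Since $\calU$ is smooth, the rational map $\Gamma\circ e$ is given by a line
bundle $L'$ and an element $\omega\in\bigwedge^rV^*\otimes H^0(L')$ whose zero
locus is the indeterminacy locus. This locus has codimension at least two, so it
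misses a general fiber $\ell$. Thus $L'$ has degree $b=b_\ell$ on the fibers,
with $\ell\in S^\circ$. The map $\Gamma\circ e$ is regular near $\calU_0$ and
constant on it. Hence $L'$ and $L$ are both trivial on $\calU_0$, and the
description of the Picard group of a projective bundle gives $L'\simeq L^b$.
Each $df_i$ is conormal to $Y$, so $\omega\wedge e^*df_i=0$.

Let $W$ be a component of the intersection of the pullbacks to $\calU$ of
$\sigma+1$ general hyperplanes. By Bertini's theorem, $W$ is smooth of dimension
\[
 m+1-y-\sigma\ge r-c+1.
\]
Moreover $L|_W$ is nef and big, $\omega|_W\ne0$, and $e(W)$ is disjoint from
$\Sigma$. Lemma~\ref{lem:koszul}, with $\theta_i=e^*df_i$, gives
$b\ge\sum(d_i-1)$. Now apply \eqref{eq:upper}.
\end{proof}

\section{Partial Frames and a Flag Inequality}\label{sec:flags}
We describe a plane by a basis and apply Proposition~\ref{prop:lines} to two
consecutive basis vectors. The following notation remains in force for the rest
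of the paper.

Put $K=k+1$. Let $R_{j,e}$ be the space of forms of degree $e$ in
$t_1,\ldots,t_j$, and set
\[
 D_j=\dim R_{j,d-1}=\binom{d+j-2}{d-1},\qquad
 M_j=\dim R_{j,d}=D_1+\cdots+D_j,\qquad \epsilon_j=jN-M_j,
\]
with $D_j=0$ for $j\le0$. Then $D=D_K$ and $\delta=\epsilon_K-K^2$. The
hypothesis of Theorem~\ref{thm:main}(ii) reads
$N\ge\min\{D_K+D_{K-1},D_{K+2}\}$.

Let $F$ denote both an equation of $X$ and the associated symmetric $d$-linear
form. For $x=(x_1,\ldots,x_j)\in V^j$, define $F_\lambda(x)\in\CC$ and
$G_\mu(x)\in V^*$, linearly in $\lambda\in R_{j,d}$ and $\mu\in R_{j,d-1}$, by
\[
 F_{t_{i_1}\cdots t_{i_d}}(x)=F(x_{i_1},\ldots,x_{i_d}),\qquad
 G_{t_{i_1}\cdots t_{i_{d-1}}}(x)=F(x_{i_1},\ldots,x_{i_{d-1}},\,\cdot\,).
\]
These constructions are $\GL_j$-equivariant. The common zero locus
$\calF_j\subset V^j$ of all the $F_\lambda$ consists of the tuples on whose span
$F$ vanishes. The linearly independent tuples in $\calF_K$ form a principal
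$\GL_K$-bundle over $F_k(X)$.

A closed $\GL_j$-stable subvariety $Z\subset V^j$ is stable under all $j\times j$
matrices. Its projection $Z_i$ to the first $i$ factors is therefore closed.
Put $s_i(Z)=\dim Z_i-\dim Z_{i-1}$. This is the transcendence degree of $x_i$
over $x_1,\ldots,x_{i-1}$ in the function field of $Z$. Since $Z$ is stable under
permutations, $s_1\ge s_2\ge\cdots\ge s_j$.

The next lemma is a form of the tangency bound of Beheshti--Riedl
\cite[Lemma~2.1 and \S3]{BR}.

\begin{lem}\label{lem:BR}
Let $Z\subset V^j$ be a closed $\GL_j$-stable subvariety. Suppose that for each
$x\in Z$ there is $\mu\ne0$ with $G_\mu(x)=0$. Then $s_j(Z)\le D_j-1$.
\end{lem}
\begin{proof}
Call $\mu$ monic if its coefficient of $t_j^{d-1}$ is one. A general
$\GL_j$-translate of a nonzero form is a multiple of a monic form. Hence the
points satisfying $G_\mu(x)=0$ for some monic $\mu$ form a dense constructible
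subset of $Z$. Fix $x_1,\ldots,x_{j-1}$ and a monic $\mu$. The leading forms of
the equations $G_\mu(x)=0$ in $x_j$ are, up to a constant, the partial
derivatives of $F$. They have no common zero in $\PP^n$, so there are finitely
many solutions $x_j$. The monic forms depend on $D_j-1$ parameters.
\end{proof}

\begin{prop}\label{prop:flag}
Let $S\subset F_k(X)$ be a closed subvariety, let $Z\subset\calF_K$ be the
closure of the set of bases of its members, and put $s_i=s_i(Z)$. If
$s_{j-1}+s_j>N$ for some $2\le j\le K$, then
\[
 s_j+D_j\le s_{j-1}+D_{j-1}\le\cdots\le s_1+D_1\le N.
\]
\end{prop}
\begin{proof}
The last inequality holds because $F$ vanishes on $Z_1$. The hypothesis for $j$
implies the hypothesis for all smaller indices. By induction, it remains to
prove the first inequality, given $s_{j-1}+D_{j-1}\le N$.

Fix a general point $x'\in Z_{j-2}$, and let $Z'\subset V^2$ be a component of the
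fiber of $Z_j$ over $x'$. It is $\GL_2$-stable of dimension $s_{j-1}+s_j$. It
meets the dense open subset of $Z_j$ where the vectors are independent and
$Z_j\to Z_{j-1}$ has fiber dimension $s_j$. Its first projection therefore has
dimension $s_{j-1}$. Thus $Z'$ is the closure of the set of bases of an
$m$-dimensional family of lines sweeping out a variety $Y$ of dimension $y$,
where
\[
 m=s_{j-1}+s_j-4\ge n-2,\qquad y=s_{j-1}-1.
\]

For each monomial $\mu\in R_{j-1,d-1}$, the form $f_\mu(z)=F_{t_{j-1}\mu}(x',z)$
vanishes on $Y$. There are $c=D_{j-1}\le n-y$ of these forms. The degree $d_\mu$
of $f_\mu$ is the exponent of $t_{j-1}$ in $t_{j-1}\mu$. It is also the number of
monomials in $R_{j,d-1}$ which become $\mu$ on setting $t_j=t_{j-1}$. Hence
$\sum_\mu d_\mu=D_j$.

We have $df_\mu=d_\mu G_\mu(x',z)$. So the cone over the dependency locus
$\Sigma\subset Y$ lies in the fiber over $x'$ of the closed set
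\[
 \{x\in Z_{j-1}:G_\mu(x)=0\text{ for some }0\ne\mu\in R_{j-1,d-1}\}.
\]
The components of this set are $\GL_{j-1}$-stable. Those not dominating
$Z_{j-2}$ miss the fiber. The others meet it in dimension at most $c-1$, by
Lemma~\ref{lem:BR}. Thus $\dim\Sigma\le c-2$, and Proposition~\ref{prop:lines}
applies with $\sigma=c-2$. It gives
\[
 s_{j-1}+s_j-4\le2s_{j-1}-4-(D_j-D_{j-1}).\qedhere
\]
\end{proof}

\section{Stable Varieties of Forms}\label{sec:forms}
We prove Theorem~\ref{thm:forms} by comparing the tangent spaces of $\calY$ with
those of its restrictions to fewer variables. In this section $K\ge1$ and $d\ge3$
are arbitrary.

A \emph{stable variety} is a closed $\GL_K$-stable subvariety
$\calY\subset R_{K,d}$. It is preserved by all linear substitutions, invertible
or not. Let $\gamma=\gamma(\calY)$ be as in Theorem~\ref{thm:forms}. Restricting
to a line shows that $\gamma\ge1$ if $\calY\ne0$.

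Let $e_1,\ldots,e_K$ be the basis of $\CC^K$ dual to $t_1,\ldots,t_K$, and put
$H_j=\langle e_1,\ldots,e_j\rangle$. Restriction to $H_j$ maps $\calY$ onto the
stable variety $\calY_j=\calY\cap R_{j,d}$. By stability, we may regard $\calY_j$
as a set of forms on any $j$-dimensional space. For a smooth point
$\lambda\in\calY_j$, define
\[
 U_j(\lambda)=\{l\in R_{j,1}:l\,R_{j,d-1}\subset T_\lambda\calY_j\},
\]
and let $P_j(\lambda)\subset H_j$ be the common kernel of these linear forms.
Let $\nu_j$ be the minimum of $\dim U_j(\lambda)$. It is attained on a dense open
$\GL_j$-stable subset $\calY_j^\circ$, on which $U_j$ is an equivariant morphism
to a Grassmannian.

If $j>\gamma$, then $\calY_j\ne R_{j,d}$, and so $\nu_j<j$. Let $\gamma<j<K$. Take
$\lambda\in\calY_{j+1}^\circ$ and a hyperplane $H=\ker t\subset H_{j+1}$, with
$t\notin U_{j+1}(\lambda)$ and $\lambda|_H\in\calY_j^\circ$. A general pair
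$(\lambda,t)$ has these properties. Restriction to $H$ is linear, so it maps
$U_{j+1}(\lambda)$ injectively into $U_j(\lambda|_H)$. Hence
$\nu_{j+1}\le\nu_j$, and for every such pair
\begin{equation}\label{eq:compatible}
 P_j(\lambda|_H)=P_{j+1}(\lambda)\cap H\qquad\text{if }\nu_{j+1}=\nu_j.
\end{equation}

\subsection{Leading Monomials of the Conormal Space}
We produce conormal vectors by expanding an equation of $\calY_j$ along a moving
subspace. This device is taken from Draisma \cite{Draisma} and
Bik--Draisma--Eggermont \cite[\S2]{BDE}.

\begin{lem}\label{lem:monomials}
The dimension of $\calY$ is at most the number of sequences
$1\le i_1\le\cdots\le i_d\le K$ such that
\[
 i_1\le\gamma,\qquad\text{and}\qquad
 i_1\le\nu_{i_2-1}\ \text{ if }\ i_2\ge\gamma+2.
\]
In particular, $\codim\calY\ge\dim R_{K-\gamma,d}$.
\end{lem}
\begin{proof}
We may assume $\gamma<K$. Choose $\lambda\in\calY$ general, and put
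$\lambda_j=\lambda|_{H_j}$. For all $j>\gamma$, equivariance gives
\begin{equation}\label{eq:general}
 \lambda_j\in\calY_j^\circ,\qquad t_j^d\notin T_{\lambda_j}\calY_j,\qquad
 P_j(\lambda_j)\cap H_{\nu_j}=0.
\end{equation}
Let $\calN_j\subset R_{j,d}^*=\Sym^dH_j$ be the conormal space of $\calY_j$ at
$\lambda_j$. A linear form $u\in R_{j,1}$ defines a derivation $\partial_u$ of
$\Sym H_j$, which is transpose to multiplication by $u$. Since the powers
$u^{d-1}$ span $R_{j,d-1}$, the vectors $\partial_u^{d-1}\eta$, for
$u\in R_{j,1}$ and $\eta\in\calN_j$, span $P_j(\lambda_j)$.

Let $\eta\in\calN_j$ be the differential of a polynomial $\Psi$ vanishing on
$\calY_j$. For $a=(a_{j+1},\ldots,a_K)$, define $\iota_a\colon H_j\to\CC^K$ by
$\iota_a(z)=z+u(z)\sum_{l>j}a_le_l$. The function
$\lambda'\mapsto\Psi(\lambda'\circ\iota_a)$ vanishes on $\calY$. Its differential
at $\lambda$ is
\[
 (\iota_a)_*\eta_a=\sum_\beta\frac{a^\beta e^\beta}{\beta!}\,
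 \partial_u^{|\beta|}\eta_a\in\calN_K.
\]
Here $e^\beta$ runs over the monomials in $e_{j+1},\ldots,e_K$, and
$\eta_a\in\Sym^dH_j$ is the differential of $\Psi$ at $\lambda\circ\iota_a$. It is
polynomial in $a$, with $\eta_0=\eta$. Taking the coefficient of $a^\beta$, we find
an element of $\calN_K$ of the form
\begin{equation}\label{eq:conormal}
 e^\beta\,\partial_u^{|\beta|}\eta+\sum_{\beta'}e^{\beta'}\zeta_{\beta'},
 \qquad\zeta_{\beta'}\in\Sym H_j,
\end{equation}
where $e^{\beta'}$ runs over the proper divisors of $e^\beta$.

Order the monomials lexicographically, with $e_K>\cdots>e_1$. Every monomial of
the sum in \eqref{eq:conormal} is smaller than every multiple of $e^\beta$. First
take $j=\gamma+1$ and $u=t_j$. By \eqref{eq:general}, some $\eta\in\calN_j$ has
leading monomial $e_j^d$. Thus every monomial of degree $d$ in
$e_{\gamma+1},\ldots,e_K$ is a leading monomial of an element of $\calN_K$. Next
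take any $j>\gamma$ and $|\beta|=d-1$, and form linear combinations over $u$ and
$\eta$. By \eqref{eq:general}, the leading monomials of $P_j(\lambda_j)$ are
$e_{\nu_j+1},\ldots,e_j$. Thus $e_ie^\beta$ is a leading monomial of an element of
$\calN_K$ for $\nu_j<i\le j$.

Taking $j=i_2-1$, we see that every remaining monomial $e_{i_1}\cdots e_{i_d}$
satisfies the stated conditions. The number of remaining monomials is
$\dim\calY$.
\end{proof}

\subsection{Reduction to a Linear Subspace}
We say that $\calY$ \emph{reduces to} a stable variety
$\calY'\subset R_{K-\nu,d}$ if every $\lambda\in\calY$ restricts to a member of
$\calY'$ on some subspace of codimension $\nu$. The Grassmannian is proper, so it
suffices to check this for general $\lambda$. Counting parameters then gives
\begin{equation}\label{eq:reduction}
 \dim\calY\le\nu(K-\nu)+(D_K+D_{K-1}+\cdots+D_{K-\nu+1})+\dim\calY'.
\end{equation}

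\begin{lem}\label{lem:reduction}
Suppose that $\nu_j=\nu_{j+1}=\nu\ge1$ for some $\gamma<j<K$. Then $\calY$
reduces to a stable variety $\calY'\subset R_{K-\nu,d}$ with
$\gamma(\calY')\le\gamma-2\nu$.
\end{lem}
\begin{proof}
We first show that
\begin{equation}\label{eq:translation}
 \lambda+U_{j+1}(\lambda)R_{j+1,d-1}\subset\calY_{j+1}
\end{equation}
for $\lambda$ in the dense open set $\Omega\subset\calY_{j+1}^\circ$ of forms
whose restriction to a general hyperplane lies in $\calY_j^\circ$. Put
$U=U_{j+1}(\lambda)$. The differential of $U_{j+1}$ sends a tangent vector
$\dot\lambda$ to a linear map $\dot U\colon U\to R_{j+1,1}/U$. Let $t$ be a general
linear form. By \eqref{eq:compatible}, for $\lambda'$ near $\lambda$ the space
$U_{j+1}(\lambda')+\CC t$ is a regular function of the restriction of $\lambda'$
to $\ker t$. So if $t$ divides $\dot\lambda$, the image of $\dot U$ lies in
$(U+\CC t)/U$.

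Two general linear forms $t,t'$ are independent modulo $U$, because
$j+1-\nu\ge2$. Hence $\dot U=0$ for $\dot\lambda\in tt'UR_{j+1,d-3}$. Such vectors
span $UR_{j+1,d-1}$. The morphism $U_{j+1}$ on $\Omega$ is equivariant with
homogeneous target, so it is smooth. The constant vector fields in
$UR_{j+1,d-1}$ are therefore tangent to its fiber over $U$ at every point. They
preserve the ideal of the closure of that fiber, and Taylor's formula gives
\eqref{eq:translation}.

Next we extend the subspaces $P_j$ to all $K$ variables. Put $P_j'=P_j$ and
$P_{j+1}'=P_{j+1}$. For $j<i\le K$, we construct equivariant rational maps $P_i'$
from $\calY_i$ to the subspaces of codimension $\nu$ in $H_i$, such that
\[
 P_{i-1}'(\lambda|_H)=P_i'(\lambda)\cap H
\]
for general $\lambda\in\calY_i$ and a general hyperplane $H$. The case $i=j+1$ is
\eqref{eq:compatible}. Suppose $P_i'$ is constructed, and let
$\lambda\in\calY_{i+1}$ be general. For general hyperplanes $H$ and $H'$, the
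spaces $P_i'(\lambda|_H)$ and $P_i'(\lambda|_{H'})$ have dimension $w=i-\nu\ge2$.
Both contain the $(w-1)$-dimensional space $P_{i-1}'(\lambda|_{H\cap H'})$. Hence
any two members of the closure of the irreducible family $\{P_i'(\lambda|_H)\}_H$
meet in dimension at least $w-1$. By elementary linear algebra, all members of
such a family contain a common $(w-1)$-dimensional space, or all lie in a common
$(w+1)$-dimensional space. The first case is impossible, since no nonzero vector
lies in a general hyperplane. We define $P_{i+1}'(\lambda)$ to be the span of the
family. It has the required properties.

Let $\calY'$ be the closure of the set of forms $\lambda|_{P_K'(\lambda)}$, for
general $\lambda\in\calY$ and all choices of a basis of $P_K'(\lambda)$. It is a
stable variety to which $\calY$ reduces. For a general $(j+1)$-dimensional
subspace $H\subset\CC^K$, we have $P_{j+1}(\lambda|_H)=P_K'(\lambda)\cap H$. The
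restrictions of $\lambda$ to these intersections are dense in
$\calY'_{j+1-\nu}$. So \eqref{eq:translation} shows that $\calY_{j+1}$ contains
every form whose restriction to some subspace of codimension $\nu$ lies in
$\calY'_{j+1-\nu}$.

The form $t_1^d+\cdots+t_{\gamma+1}^d$ does not lie in $\calY_{j+1}$. One linear
equation cancels any one or two of its terms. On a suitable subspace of
codimension $\nu$, it therefore restricts to $t_1^d+\cdots+t_g^d$ with
$g=\max\{0,\gamma+1-2\nu\}$. Hence $0\le\gamma(\calY')<g$, which proves the lemma.
\end{proof}

Let $B(K,\gamma)$ be the number of sequences $1\le i_1\le\cdots\le i_d\le K$ with
$i_1\le\gamma$ and $i_1+i_2\le2\gamma+2$. It is nondecreasing in both arguments.

\begin{prop}\label{prop:structure}
There is an integer $0\le\nu\le\gamma/2$ such that $\calY$ reduces to a stable
variety $\calY'\subset R_{K-\nu,d}$ with $\dim\calY'\le B(K,\gamma-2\nu)$.
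\end{prop}
\begin{proof}
If Lemma~\ref{lem:reduction} applies, use induction on $\gamma$ and compose the
reductions. Otherwise the sequence $\nu_{\gamma+1},\nu_{\gamma+2},\ldots$ decreases
strictly as long as it is positive. Since $\nu_{\gamma+1}\le\gamma$, we get
$\nu_j\le\max\{0,2\gamma+1-j\}$ for $j>\gamma$. Lemma~\ref{lem:monomials} now gives
$\dim\calY\le B(K,\gamma)$, and we take $\nu=0$.
\end{proof}

\subsection{The Dimension Estimate}
Put $\rho=1$ for $d=3$, and $\rho=14/15$ for $d\ge4$.

\begin{lem}\label{lem:count}
For all $K\ge1$ and $\gamma\ge0$, one has $2B(K,\gamma)\le\rho\gamma D_{K+2}$.
\end{lem}
\begin{proof}
Sort the sequences by their last entry. This shows that $B(K,\gamma)$ in degree
$d+1$ is the sum of the numbers $B(K',\gamma)$ in degree $d$, over $1\le K'\le K$.
In the same way, $D_{K+2}$ in degree $d+1$ is at least the sum of the numbers
$D_{K'+2}$ in degree $d$. It therefore suffices to treat $d=3$ and $d=4$.

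Let $w(t)=\binom{K-t+d-2}{d-2}$ for $t\le K$, and $w(t)=0$ for $t>K$. Given
$i_2=t\le2\gamma+1$, there are $\min\{t,\gamma,2\gamma+2-t\}$ choices of $i_1$ and
$w(t)$ choices of $i_3,\ldots,i_d$. Thus
\[
 B(K,\gamma)=\sum_{i=1}^{\gamma}\sum_{l=0}^{\gamma+1}w(i+l).
\]
Over these $\gamma(\gamma+2)$ pairs, $i+l$ has mean $\gamma+1$ and variance
$(\gamma+1)^2/6$.

Suppose $1\le\gamma\le K/2$. Then $i+l\le K+1$, and the polynomial expression for
$w$ is valid in every term. For $d=3$ we obtain
\[
 2B(K,\gamma)/\gamma=2(\gamma+2)(K-\gamma)\le(K+2)^2/2\le D_{K+2}.
\]
For $d=4$, put $L=K+5/2$ and $\tau=(\gamma+2)/L\le2/3$. Then
\[
 \frac{2B(K,\gamma)}{\gamma}
 =(\gamma+2)\Bigl((L-\gamma-2)^2+\frac{(\gamma+1)^2}{6}-\frac14\Bigr)
 \le L^3\Bigl(\tau(1-\tau)^2+\frac{\tau^3}{6}\Bigr).
\]
On $[0,2/3]$ the last factor is largest at $\tau=(4-\sqrt2)/7$, where it equals
$(20+2\sqrt2)/147<7/45$. Since $L^3\le(K+2)(K+3)(K+4)=6D_{K+2}$, the right side is
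at most $\frac{14}{15}D_{K+2}$.

Now let $\gamma\ge\lfloor K/2\rfloor$, so that $K-\gamma\le(K+1)/2$. Replacing
$\gamma$ by $\gamma+1$ adds at most two choices of $i_1$ for each $i_2>\gamma$,
and none for $i_2\le\gamma$. So $2B$ increases by at most
$4\sum_{t>\gamma}w(t)=4D_{K-\gamma}$. This is at most $(K+1)(K+3)/2$ for $d=3$, and
at most $(K+1)(K+3)(K+5)/12$ for $d=4$. In both cases it is at most
$\rho D_{K+2}$, and induction on $\gamma$ finishes the proof.
\end{proof}

When $d\ge4$ and $k=K-1\ge30d$, we use the following estimates:
\begin{equation}\label{eq:numerics}
\begin{gathered}
 D_{j+1}\le\tfrac{31}{30}D_j\quad(j\ge k-1),\qquad D_K-D_{K-1}\ge3K,\\
 D_K\ge2000K,\qquad\rho D_{K+2}\le D_K-2K.
\end{gathered}
\end{equation}
Indeed, $D_{j+1}/D_j=1+(d-1)/j$, while $D_K-D_{K-1}\ge\binom{K+1}{2}$,
$D_K\ge K^3/6$ and $K\ge121$. The last estimate then follows from
$\frac{14}{15}(\frac{31}{30})^2<1-\frac1{1000}$.

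\begin{proof}[Proof of Theorem~\ref{thm:forms}]
Choose $\nu$ and $\calY'$ as in Proposition~\ref{prop:structure}. By
\eqref{eq:reduction} and Lemma~\ref{lem:count},
\begin{equation}\label{eq:forms}
 \dim\calY\le\nu(D_K+K-1)+\frac{\gamma-2\nu}{2}\,\rho D_{K+2}
 \le\frac\gamma2\max\{D_K+K-1,\ \rho D_{K+2}\}.
\end{equation}
The maximum is at most $D_{K+2}$, which gives the first assertion.

Assume $d\ge4$ and $k\ge30d$. By \eqref{eq:numerics},
$\dim\calY'\le(\gamma-2\nu)(D_K/2-K)$. This settles the case $\nu=0$. If $\nu\ge2$,
the other terms of \eqref{eq:reduction} add up to at most
\[
 \nu K+\nu D_K-3(\nu-1)K\le\nu D_K,
\]
and again $\dim\calY\le\gamma D_K/2$. If $\nu=1$ and $\gamma\ge3$, then
\[
 \dim\calY\le D_K+K-1+(\gamma-2)(D_K/2-K)\le\gamma D_K/2.
\]
If $\nu=1$ and $\gamma=2$, then $\calY'=0$, so every member of $\calY$ vanishes on
a hyperplane.
\end{proof}

\section{Exponential Sums over Finite Fields}\label{sec:sums}
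We convert the estimates of \S\ref{sec:forms} into point counts for $\calF_j$.
For a homogeneous polynomial $f$ of degree at least two on a vector space, let
$\kappa(f)$ be the codimension of the cone $\{df=0\}$. This function of $f$ is
lower semicontinuous, and it is additive for sums of polynomials in disjoint sets
of variables.

The form $F$ is defined over a finitely generated subring of $\CC$ containing
$1/d!$. The arguments below involve finitely many constructible sets, each defined
over this ring by conditions that make sense over any field. By
\cite[\S9]{EGA}, there is a closed point at which $X$ remains smooth, all these
sets keep their dimensions, and $F_k(X)$ keeps the number and the dimensions of
its geometric components. We let $\FF_q$ run over the finite extensions of its
residue field over which these components are defined. Dimensions are computed
over $\CC$, the symbol $\#$ counts $\FF_q$-points, and implied constants are
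independent of $q$. Let $\psi$ be a nontrivial additive character of $\FF_q$.

\subsection{The Basic Count}
The following consequence of Deligne's theorem is well known. Compare
\cite{Katz}.

\begin{lem}\label{lem:deligne}
Let $f\in\FF_q[z_1,\ldots,z_m]$ have degree at most $e$, where $2\le e\le d$, and
let $f_e$ be its part of degree $e$. Then
\[
 \Bigl|\sum_{z\in\FF_q^m}\psi(f(z))\Bigr|\le C\,q^{m-\kappa(f_e)/2},
\]
where $C$ depends only on $m$ and $e$.
\end{lem}
\begin{proof}
Put $c=\kappa(f_e)$, which we may assume positive. By Bertini's theorem, $f_e$ is
nonsingular on a general $c$-dimensional subspace over $\overline{\FF}_q$. So the
discriminant of $f_e\circ\iota$ is a nonzero polynomial in the $m\times c$ matrix
$\iota$, of degree bounded in terms of $m$ and $e$. If $q$ exceeds this bound, we
can choose the subspace over $\FF_q$. On each of its cosets, $f$ has degree $e$
prime to $q$ and a nonsingular leading form. By \cite[Th\'eor\`eme~8.4]{Deligne},
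the sum over the coset has absolute value at most $(e-1)^cq^{c/2}$. The remaining
values of $q$ are absorbed in $C$.
\end{proof}

For $\lambda\in R_{j,d}(\FF_q)$, put
$\Theta(\lambda)=\sum_{x\in V^j(\FF_q)}\psi(F_\lambda(x))$. Orthogonality of
characters and Lemma~\ref{lem:deligne} give
\begin{equation}\label{eq:orthogonality}
 q^{M_j}\,\#\calF_j=q^{jN}+\sum_{\lambda\ne0}\Theta(\lambda),\qquad
 \Theta(\lambda)=O\bigl(q^{jN-\kappa(F_\lambda)/2}\bigr).
\end{equation}
The set $\{\lambda:\kappa(F_\lambda)\le c\}$ is closed and $\GL_j$-stable, so each
of its components $\calY$ is a stable variety. For
$\lambda=t_1^d+\cdots+t_\gamma^d$ we have $F_\lambda(x)=F(x_1)+\cdots+F(x_\gamma)$,
and smoothness of $X$ gives $\kappa(F_\lambda)=\gamma N$. Hence
\begin{equation}\label{eq:gamma}
 \gamma(\calY)\,N\le c.
\end{equation}
In particular, $\kappa(F_\lambda)\ge N$ for every $\lambda\ne0$.

\begin{prop}\label{prop:count}
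Let $N_0\le N$. Suppose that every stable variety $\calY\subset R_{j,d}$ satisfies
$\dim\calY\le\gamma(\calY)N_0/2$. Then
\[
 \#\calF_j=q^{\epsilon_j}+O\bigl(q^{\epsilon_j-(N-N_0)/2}\bigr).
\]
\end{prop}
\begin{proof}
Let $\calY$ be a nonzero component of $\{\kappa(F_\lambda)\le c\}$. Then
$\gamma(\calY)\ge1$, and \eqref{eq:gamma} gives $\dim\calY-c/2\le-(N-N_0)/2$. So
the nonzero forms with $\kappa(F_\lambda)=c$ contribute $O(q^{jN-(N-N_0)/2})$ to
\eqref{eq:orthogonality}. Sum over the finitely many values of $c$.
\end{proof}

\subsection{Forms with a Linear Factor}
In this subsection we assume
\begin{equation}\label{eq:range}
 d\ge4,\qquad k\ge30d,\qquad D_K<N<D_K+K.
\end{equation}
For $v\ne0$ with $F(v)=0$, let $V_v\subset V$ be the kernel of
$F(v,\ldots,v,\,\cdot\,)$. Let $Q^v$ be the restriction to $V_v$ of the polar form
$z\mapsto F(v,z,\ldots,z)$, which has degree $d-1$. For $g\in R_{k,d-1}$, define
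the form $Q^v_g$ on $V_v^k$ from $Q^v$ in the same way as $F_\lambda$ was defined
from $F$.

\begin{lem}\label{lem:polar}
For every $c\ge0$, the set of pairs $(v,g)$ with $v\ne0$, $F(v)=0$, $g\ne0$ and
$\kappa(Q^v_g)\le c$ has dimension at most $D_k+1+c/2$.
\end{lem}
\begin{proof}
We stratify the vectors $v$ by $b=\kappa(Q^v)$. If $b=0$, then $Q^v=0$. Since
$v\in V_v$, the second fundamental form $F(v,\ldots,v,z,z')$ then vanishes on
$V_v$. So the Gauss map of $X$ has zero differential at $[v]$. It would contract
any curve of such points, and it is finite. These vectors $v$ therefore form a set
of dimension at most one, which gives the assertion for $b=0$.

Let $b\ge1$. The cone
\[
 J=\{(v,z)\in V^2:F(v,z,\ldots,z,\,\cdot\,)=0\}
\]
meets the diagonal only at the origin, so $\dim J\le N$. On the critical locus of
$Q^v$, the linear form $F(v,z,\ldots,z,\,\cdot\,)$ vanishes on the hyperplane
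$V_v$, and one further homogeneous equation makes it zero. The fiber of $J$ over
$v$ therefore has dimension at least $N-2-b$. Hence the stratum has dimension at
most $b+2$.

Fix $v$ in the stratum, and let $\calY\subset R_{k,d-1}$ be a nonzero component of
$\{g:\kappa(Q^v_g)\le c\}$. It is a stable variety, and as in \eqref{eq:gamma} its
invariant $\gamma\ge1$ satisfies $\gamma b\le c$. It suffices to show that
\[
 \codim\calY\ge b+1-\gamma b/2.
\]
For $\gamma\ge4$, the right side is at most zero. For $\gamma=2,3$, it is at most
one, and $\calY$ is a proper subvariety because $k>3$. For $\gamma=1$,
Lemma~\ref{lem:monomials} in degree $d-1$ and \eqref{eq:numerics} give
\[
 \codim\calY\ge D_{k-1}\ge(\tfrac{30}{31})^2D_K\ge\tfrac12(D_K+K)+1\ge b/2+1.
 \qedhere
\]
\end{proof}

\begin{prop}\label{prop:two-terms}
Under the assumptions \eqref{eq:range},
\[
 \#\calF_K=q^{\epsilon_K}+\#\PP^k\cdot q^{\epsilon_k}
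 +O\bigl(q^{\epsilon_K-1/2}+q^{\epsilon_k+1}\bigr).
\]
\end{prop}
\begin{proof}
We use \eqref{eq:orthogonality} with $j=K$. Let $\calR\subset R_{K,d}$ be the
variety of forms with a linear factor. By Theorem~\ref{thm:forms} and
\eqref{eq:gamma}, a component $\calY$ of $\{\kappa(F_\lambda)\le c\}$ not
contained in $\calR$ has dimension at most $\gamma(\calY)(N-1)/2\le(c-1)/2$. The
forms outside $\calR$ therefore contribute $O(q^{KN-1/2})$.

Let $\calR'\subset\calR$ consist of the forms divisible by a product of two linear
forms. By \eqref{eq:numerics},
\[
 \dim\calR'\le D_K-D_k+2k\le D_K/31+2K\le D_K-N/2.
\]
Since $\kappa(F_\lambda)\ge N$ for $\lambda\ne0$, the sum of $|\Theta(\lambda)|$
over the nonzero members of $\calR'$ is $O(q^{kN+D_K})$. An $\FF_q$-point of
$\calR\setminus\calR'$ has a unique linear factor up to scalars, which is simple
and defined over $\FF_q$. A nonzero form has at most $d$ linear factors, and
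$\Theta$ is invariant under $\GL_K(\FF_q)$. It follows that
\begin{equation}\label{eq:linear-factor}
 \sum_{0\ne\lambda\in\calR}\Theta(\lambda)
 =\#\PP^k\sum_{g\ne0}\sum_{g'}\Theta(t_Kg+t_K^2g')+O(q^{kN+D_K}),
\end{equation}
where $g\in R_{k,d-1}$ and $g'\in R_{K,d-2}$. These two spaces have dimensions
$D_k$ and $D_K-D_k$.

Expand $\Theta$ as a sum over $(x_1,\ldots,x_k,v)$. The terms with $v=0$ contribute
\[
 (q^{D_k}-1)\,q^{D_K-D_k}\,q^{kN}=q^{kN+D_K}+O(q^{kN+D_K-k})
\]
to the double sum. For $v\ne0$, sum first over the coefficients of $t_K^{d-2}$ and
of $t_K^{d-3}t_i$, $1\le i\le k$, in $g'$. The result vanishes unless $F(v)=0$ and
$x_1,\ldots,x_k\in V_v$, so we may impose these conditions. For fixed $v$, $g$ and
$g'$, the phase is then a polynomial of degree at most $d-1$ on $V_v^k$, whose part
of degree $d-1$ is $Q^v_g$. By Lemmas~\ref{lem:deligne} and~\ref{lem:polar}, the
terms with $\kappa(Q^v_g)=c$ contribute
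\[
 O\bigl(q^{D_K-D_k}\,q^{D_k+1+c/2}\,q^{k(N-1)-c/2}\bigr)=O(q^{kN+D_K+1-k}).
\]
Thus \eqref{eq:linear-factor} equals $\#\PP^k\cdot q^{kN+D_K}+O(q^{kN+D_K+1})$.
Divide by $q^{M_K}$, and use $kN+D_K-M_K=\epsilon_k$.
\end{proof}

\section{Dimension Bounds and Irreducibility}\label{sec:proof}
We now combine the flag inequality and the point counts. By Debarre--Manivel
\cite[Th\'eor\`eme~2.1]{DM}, every hypersurface of degree $d\ge3$ in $\PP^n$
contains a $k$-plane if $\delta(n,d,k)\ge0$. A direct calculation gives
\begin{equation}\label{eq:delta}
 \delta(n,d,k)=\delta(n-2,d,k-1)+n-D,\qquad
 \delta(n-2,d,k-1)=k\,(n-1-k-D/d).
\end{equation}
Since $D(1-1/d)\ge(k+1)(k+2)/3\ge k+1$, we have $\delta\ge0$ for $n\ge D$. This
proves nonemptiness in parts (i) and (ii) of Theorem~\ref{thm:main}. For the
dimension statements, only the upper bounds remain.

\begin{proof}[Proof of Theorem~\ref{thm:main}\textup{(i)}]
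Let $I_j$ be the number of linearly independent tuples in $\calF_j(\FF_q)$, so that
$I_K=\#\GL_K\cdot\#F_k(X)$. Every component of $F_k(X)$ has dimension at least
$\epsilon_K-K^2$. By the Lang--Weil estimate \cite{LW}, it suffices to prove that
$I_K=O(q^{\epsilon_K})$ for $N\ge D_K+1$, and that $I_K\le(1+o(1))q^{\epsilon_K}$
for $N\ge D_K+2$.

If $N\ge D_K+K$, then \eqref{eq:numerics} and \eqref{eq:forms} allow us to apply
Proposition~\ref{prop:count} with $j=K$ and $N_0=D_K+K-1<N$. This gives both
assertions. We may therefore assume \eqref{eq:range}.

Apply \eqref{eq:forms} in $k$ and in $k-1$ variables. By \eqref{eq:numerics},
Proposition~\ref{prop:count} holds for $j=k$ with $N_0=D_K-2K$. It holds for
$j=k-1$ with $N_0=D_K$. Since $\epsilon_k-\epsilon_{k-1}=N-D_k\ge3K$, we obtain
\[
 \#\calF_k=q^{\epsilon_k}+O(q^{\epsilon_k-K}),\qquad
 \#\calF_{k-1}=O(q^{\epsilon_k-3K}).
\]
Regard a tuple as a linear map to $V$, and sort the tuples by their kernels. There
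are at most $\#\PP^{k-1}\cdot\#\calF_{k-1}$ dependent tuples in $\calF_k$, so
$I_k=q^{\epsilon_k}+O(q^{\epsilon_k-K})$. In $\calF_K$ there are exactly
$\#\PP^k\cdot I_k$ tuples of rank $k$, and at most $\#\Gr(2,K)\cdot\#\calF_{k-1}$
tuples of smaller rank. Hence
\[
 \#\calF_K-I_K=\#\PP^k\cdot q^{\epsilon_k}+O(q^{\epsilon_k}).
\]
This cancels the second term in Proposition~\ref{prop:two-terms}, and leaves
\[
 I_K=q^{\epsilon_K}+O\bigl(q^{\epsilon_K-1/2}+q^{\epsilon_k+1}\bigr).
\]
Both assertions follow, because $\epsilon_K-\epsilon_k=N-D_K$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}\textup{(ii)}]
If $N\ge D_{K+2}$, Theorem~\ref{thm:forms} and Proposition~\ref{prop:count} give
$\#\calF_K=O(q^{\epsilon_K})$. The Lang--Weil estimate then gives
$\dim F_k(X)\le\delta$.

Suppose $N\ge D_K+D_{K-1}$. Let $S$ be a component of $F_k(X)$, and use the
notation of Proposition~\ref{prop:flag}. Then $\dim S+K^2=s_1+\cdots+s_K$, and we
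must show that this is at most $\sum_{i=1}^K(N-D_i)$. If $s_{K-1}+s_K>N$, this
follows from that proposition. Otherwise
\[
 s_{K-1}+s_K\le N\le(N-D_{K-1})+(N-D_K),
\]
and it remains to check that $s_i\le N-D_i$ for $i\le K-2$. This is clear for
$i=1$, and it follows from Proposition~\ref{prop:flag} if $s_{i-1}+s_i>N$. In the
remaining case $s_i\le N/2\le N-D_i$, since $N\ge2D_i$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}\textup{(iii)}]
The hypothesis is $d-1\ge N-2K+2$. Let $S$ be a component of $F_k(X)$, with its
reduced structure, and let $\PP(A)$ be a general member. On $\PP(A)$, the
differential $dF$ takes values in $(V/A)^*$ and has no zero. Hence $N\ge2K$.

We claim that $s_1+s_2\le N$. If not, Proposition~\ref{prop:flag} gives
$s_1\ge s_2+d-1$. Then $2s_1\ge N+d\ge2N-2K+3$, so $s_1-K$ exceeds $b=N-2K+1$. By
generic smoothness, evaluation of $T_AS\subset\Hom(A,V/A)$ at a general $z\in A$
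has rank $s_1-K$. Choose $b$ tangent vectors with generically independent values,
and lift them to linear maps $\phi_1,\ldots,\phi_b\colon A\to V$. If $\alpha$
generates $\bigwedge^KA$, then
\[
 \omega(z)=\alpha\wedge\phi_1(z)\wedge\cdots\wedge\phi_b(z)
 \in{\textstyle\bigwedge^{N-k}}V\simeq{\textstyle\bigwedge^k}V^*
\]
is nonzero and homogeneous of degree $b$ in $z$. The linear form $dF_z$ kills $A$
and every $\phi_i(z)$, so $\omega\wedge dF=0$. Lemma~\ref{lem:koszul} applies on
$W=\PP(A)$ with $r=k$ and $c=1$. It gives $b\ge d-1$, contrary to the hypothesis.
This proves the claim.

It follows that $s_i\le\lfloor N/2\rfloor=h+1$ for all $i\ge2$. Therefore
\[
 \dim S\le N+(K-2)(h+1)-K^2=(k+1)(h-k)+(n-2h-1).\qedhere
\]
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:LT}]
Use the notation of \S\ref{sec:cone}. By properness, the points $x\in Y$ for which
$C_x$ meets $\Sing X'$ form a closed set. If it is not all of $Y$, apply
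Proposition~\ref{prop:lines} to the equation of $X'$, with $c=1$ and $\sigma=-1$.
Since $y\le n-1$ and $d\ge n$, we get $m\le2y-d-1\le n-3$, a contradiction.
\end{proof}

\subsection{Sharpness on the Fermat Hypersurface}\label{subsec:fermat}
We use the classical conical hyperplane sections, which show the sharpness of the
bounds for lines in \cite[\S3.1]{BR} and \cite[\S5.2]{Yu}. Let
$X=V(z_0^d+\cdots+z_n^d)$ and $p=[1:\zeta:0:\cdots:0]$, where $\zeta^d=-1$. The
join of $p$ with a $(k-1)$-plane on
$V(z_2^d+\cdots+z_n^d)\subset\PP^{n-2}$ is a $k$-plane on $X$. By
\eqref{eq:delta}, these planes form a family of dimension at least
\[
 \delta(n-2,d,k-1)=\delta+D-n,
\]
provided this number is nonnegative. Thus $\dim F_k(X)>\delta$ whenever $n<D$ and
$\delta\ge0$. For $k\ge2$ and $n=D-1$ the family is always nonempty, since
$D(1-1/d)\ge k+2$. So the bound $n\ge D$ cannot be lowered.

For $n=D$, the family has dimension at least $\delta$. If $F_k(X)$ were irreducible
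of dimension $\delta$, every $k$-plane on $X$ would contain $p$. It would also
contain the images of $p$ under the automorphisms of $X$, which span $\PP^n$. This
is absurd, so the irreducibility range in Theorem~\ref{thm:main}(i) is optimal too.

Finally, let $k\le h$. If $n=2h+1$, pairing the coordinates gives an $h$-plane on
$X$. If $n=2h+2$, pairing the first $2h$ coordinates gives an $(h-1)$-plane. Its
joins with the points of the Fermat curve in the last three coordinates form a
one-parameter family of $h$-planes on $X$. In both cases the $k$-planes in these
$h$-planes attain the bound in Theorem~\ref{thm:main}(iii).

\section{Comparison with Earlier Approaches}\label{sec:comparison}
We indicate which steps come from earlier work and where our two arguments stop.

\subsection{Cones and Tangency}
The inequality \eqref{eq:upper}, and the idea of computing the conormal determinant
on the cone of lines through a smooth point, are due to Yu \cite{Yu}. His lower
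bound for its degree uses one smooth equation and Schubert calculus.
Lemma~\ref{lem:koszul} replaces that step and treats many equations together.

Beheshti--Riedl \cite{BR} add one basis vector at a time. In our notation, their
argument gives $s_K\le\max\{N-D_K,D_K-1\}$, which is the expected bound once $N$ is
about $2D_K$. We add two vectors at a time and use their lemma only to bound the
dependency locus. Proposition~\ref{prop:flag} shows that $s_K\le N-D_K$ unless
$s_{K-1}+s_K\le N$. This leads to the range $N\ge D_K+D_{K-1}$.

\subsection{Point Counting and Varieties of Forms}
Browning--Vishe \cite{BV} obtain the dimension and irreducibility of spaces of
rational curves by counting points over finite fields. Mishra \cite{Mishra} treats
morphisms from $\PP^k$ by Weyl differencing. For $F_k(X)$ with $k\ge2$, his range is
$n+1>2^d(d-1)\binom{d+k-1}{k-1}$, and it also holds in characteristic greater than
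$d$. Our proof of Theorem~\ref{thm:forms} uses characteristic zero, and we claim no
such statement.

Bik--Draisma--Eggermont \cite{BDE} show that a nontrivial closed condition on forms,
stable under linear substitutions, implies bounded strength. We use their expansion
of equations, but we need the dimension of the locus with its exact leading
constant. The factor $1/2$ in Theorem~\ref{thm:forms} compensates for the square
root in Deligne's estimate. It reflects the fact that one linear equation cancels
two terms of a Fermat form.

\subsection{The Remaining Cases}
We have not optimized the constant $30$, but the second assertion of
Theorem~\ref{thm:forms} does fail for small $k$. For example, the singular ternary
forms of degree $d$ have $\gamma=2$ and form a stable variety of dimension $D+d$.
For cubics, the forms $l_1g_1+l_2g_2$ with $l_i$ linear have $\gamma=4$, and for
large $k$ they depend on $2D+k-3$ parameters. For $2\le k<30d$, and for cubics with
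$k\ge2$, the optimal bound in Question~\ref{ques:BR} therefore remains undetermined.
It lies between $D$ and the bound of Theorem~\ref{thm:main}(ii).

\begin{thebibliography}{BDE19}

\bibitem[BDE19]{BDE}
A.~Bik, J.~Draisma, and R.~H. Eggermont, \emph{Polynomials and tensors of bounded
strength}, Commun. Contemp. Math. \textbf{21} (2019), no.~7, 1850062.

\bibitem[Beh05]{B05}
R.~Beheshti, \emph{Linear subvarieties of hypersurfaces}, Int. Math. Res. Not.
(2005), no.~49, 3055--3063.

\bibitem[BR21]{BR}
R.~Beheshti and E.~Riedl, \emph{Linear subspaces of hypersurfaces}, Duke Math. J.
\textbf{170} (2021), no.~10, 2263--2288.

\bibitem[BV17]{BV}
T.~D. Browning and P.~Vishe, \emph{Rational curves on smooth hypersurfaces of low
degree}, Algebra Number Theory \textbf{11} (2017), no.~7, 1657--1675.

\bibitem[Del74]{Deligne}
P.~Deligne, \emph{La conjecture de Weil. I}, Publ. Math. Inst. Hautes \'Etudes Sci.
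\textbf{43} (1974), 273--307.

\bibitem[DM98]{DM}
O.~Debarre and L.~Manivel, \emph{Sur la vari\'et\'e des espaces lin\'eaires contenus
dans une intersection compl\`ete}, Math. Ann. \textbf{312} (1998), 549--574.

\bibitem[Dra19]{Draisma}
J.~Draisma, \emph{Topological Noetherianity of polynomial functors}, J. Amer. Math.
Soc. \textbf{32} (2019), no.~3, 691--707.

\bibitem[Gro66]{EGA}
A.~Grothendieck, \emph{\'El\'ements de g\'eom\'etrie alg\'ebrique IV, troisi\`eme
partie}, Publ. Math. Inst. Hautes \'Etudes Sci. \textbf{28} (1966), 5--255.

\bibitem[Kat99]{Katz}
N.~M. Katz, \emph{Estimates for ``singular'' exponential sums}, Int. Math. Res. Not.
(1999), no.~16, 875--899.

\bibitem[Laz04]{Laz}
R.~Lazarsfeld, \emph{Positivity in Algebraic Geometry I}, Springer-Verlag, Berlin,
2004.

\bibitem[LT10]{LT}
J.~M. Landsberg and O.~Tommasi, \emph{On the Debarre--de Jong and Beheshti--Starr
conjectures on hypersurfaces with too many lines}, Michigan Math. J. \textbf{59}
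(2010), no.~3, 573--588.

\bibitem[LW54]{LW}
S.~Lang and A.~Weil, \emph{Number of points of varieties in finite fields}, Amer. J.
Math. \textbf{76} (1954), 819--827.

\bibitem[Mis26]{Mishra}
H.~Mishra, \emph{Morphism spaces on low degree hypersurfaces}, arXiv:2609.20783,
2026.

\bibitem[Yu26]{Yu}
C.~Yu, \emph{Dimensions of Fano schemes of lines on hypersurfaces},
arXiv:2610.38812, 2026.

\end{thebibliography}
\end{document}
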